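# Zhelobenko–Stern formulas and symmetry breaking for Lorentz groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using the Zhelobenko–Stern formulas with a complex entry in the top row, we find the dimension of the space of symmetry breaking operators between arbitrary irreducible admissible representations of $SO_0(N,1)$ and $SO_0(N-1,1)$. The answer is given by two interlacing conditions. To pass from Gelfand–Tsetlin tableaux to smooth vectors, we prove Casselman's automatic continuity conjecture for all reductive spherical subgroups stable under the Cartan involution.

## 1. Introduction

Galiullin, Khoroshkin and Lyachko [GKhL], following Gerasimov, Kharchev and Lebedev [GKL], read the Zhelobenko–Stern formulas [ZS] for orthogonal Lie algebras as difference operators with complex parameters. Relations between these operators persist because they hold on a Zariski dense set of integer points. A Whittaker vector then becomes a solution of a system of difference equations, and this gives the wave functions of the $B_n$ Toda chain.

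Symmetry breaking operators also satisfy difference equations. These are continuous $G'$-maps from a representation of a group $G$ to a representation of a subgroup $G'$. For Lorentz groups, Kobayashi and Speh classified them for spherical principal series [KS1], and for differential forms and irreducible representations with trivial infinitesimal character [KS2]. In [KS2] they also treated arbitrary bundles at generic parameters and posed the general problem. Further cases in low dimension are in [PV], and the behaviour of multiplicities under translation is studied in [KS3]. Frahm and Ørsted [FO] described the operators by recurrences on $K$-types and solved these for spherical principal series. Gelfand–Tsetlin bases were recently applied to periods of discrete series of $U(n-1,1)$ in [J].

We determine the multiplicities for all irreducible admissible representations, including those with singular or non-integral infinitesimal character. The $K$-types of such a representation fill a box. Theorem 2 says that a nonzero operator exists exactly when the lower corners of the two boxes interlace and the upper corners interlace, and it gives the dimension. The Zhelobenko–Stern formulas enter twice. The non-vanishing of their coefficients forces a solution to reach the faces of the box, which gives the inequalities. Their polynomial dependence on the top row lets us continue solutions from finite-dimensional representations, which gives existence.

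This method sees only $K$-finite vectors, so we must know that every solution is continuous. Casselman's automatic continuity conjecture predicts this for spherical subgroups; see [AGKL]. The general cases known to us are subgroups containing a symmetric subgroup [BD] or the nilradical of a minimal parabolic subgroup (Casselman). Individual non-symmetric cases were computed in [Lo] and [FO]. Theorem 1 proves the conjecture for every reductive, absolutely spherical subgroup stable under the Cartan involution, in any rank. In particular, the multiplicity one theorems of Sun and Zhu [SZ] hold for Harish-Chandra modules.

The proof of Theorem 1 is microlocal and does not use the tableaux. It combines Li's regularity theorem [Li] with the Morse lemma of Kashiwara and Schapira, applied to a Kempf–Ness function. The new step is Lemma 6. We do not treat higher homology, non-reductive subgroups, or real spherical subgroups that are not absolutely spherical.

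## 2. Gelfand–Tsetlin type representations

### 2.1. Zhelobenko–Stern formulas

Let $G=SO_0(N,1)$ with $N\ge2$, and $K=SO(N)$. Put $r=[N/2]$ and $s=[(N-1)/2]$. Highest weights of $SO(N)$ and $SO(N-1)$ have $r$ and $s$ integer entries respectively. For $SO(2p)$ the last entry may be negative, and $\check\mu$ denotes $\mu$ with its sign changed. For $SO(2p+1)$ we put $\check\mu=\mu$.

Let $\mu^+$ be the partition formed by the absolute values of the entries of $\mu$. We write $\kappa\prec\mu$ if
$$\mu_1^+\ge\kappa_1^+\ge\mu_2^+\ge\kappa_2^+\ge\cdots .\tag{2.1}$$
This is the branching rule from $SO(N)$ to $SO(N-1)$, and the branching is multiplicity free.

For a highest weight $\sigma$ of $M=SO(N-1)$ and $\lambda\in\mathbb C$, let $I(\sigma,\lambda)$ be the Harish-Chandra module of the normalized principal series. It consists of sections of a bundle on $S^{N-1}$, and $I(0,\lambda)$ consists of densities of conformal weight $\lambda+\frac{N-1}2$. We have
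$$I(\sigma,\lambda)=\bigoplus_{\mu\succ\sigma}V_\mu ,$$
and the infinitesimal character has coordinates
$$\chi_0=\lambda,\qquad \chi_j=\sigma_j+\tfrac{N-1}2-j\quad(1\le j\le s).$$

Identify $\mathfrak p_{\mathbb C}$ with $E=\mathbb C^N$, and set
$$l_k(m)=m+\tfrac{N+1}{2}-k .$$
For $x\in E$ and $v\in V_\mu$ the action is [Hi], [BOO]
$$xv=\sum_{k}\big(\lambda+l_k(\mu_k)\big)\,x_{\mu+\varepsilon_k,\mu}\,v+\sum_k\big(\lambda-l_k(\mu_k-1)\big)\,x_{\mu-\varepsilon_k,\mu}\,v+\lambda\,x_{\mu,\mu}\,v.\tag{2.2}$$
Here $x_{\mu',\mu}:V_\mu\to V_{\mu'}$ is a component of multiplication by the linear function $x$ on the sphere. It does not depend on $\lambda$.

For the last basis vector of $E$, formula (2.2) is the Zhelobenko–Stern formula with top row $\chi$. In that formula, the product of the reduced coefficients of the shift $\mu\to\mu+\varepsilon_k$ and of the reverse shift is a nonzero multiple of
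$$\prod_{j=0}^s\big(l_k(\mu_k)^2-\chi_j^2\big).$$
The factors with $j\ge1$ do not vanish when both weights occur in $I(\sigma,\lambda)$. Hence $x\otimes v\mapsto x_{\mu\pm\varepsilon_k,\mu}v$ is nonzero whenever both weights occur.

### 2.2. Irreducible modules and their corners

We say that $I(\sigma,\lambda)$ is *cut at* $(k,m)$ if $m\ge0$, both $m$ and $m+1$ occur as values of $\mu_k$, and $\lambda=\pm l_k(m)$. There is at most one such pair. If there is none, then $I(\sigma,\lambda)$ is irreducible by (2.2).

If there is a cut, the module has a *lower part* $|\mu_k|\le m$ and an *upper part* $|\mu_k|>m$. The lower part is the quotient for $\lambda>0$, and the upper part is the quotient for $\lambda<0$. Both parts are irreducible, with one exception. If $N$ is even and $k=r$, the upper part is a sum $D^+\oplus D^-$ of two discrete series, distinguished by the sign of $\mu_r$.

Every irreducible Harish-Chandra module $V$ arises in this way, and it is determined by its $K$-types and infinitesimal character [Hi]. Put
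$$a_k=\min|\mu_k|,\qquad b_k=\max|\mu_k|\qquad(1\le k\le r),$$
where $\mu$ runs over the $K$-types of $V$ and $b_1=\infty$ is allowed. If $N$ is odd, let $b_{r+1}$ be the least absolute value of an integer coordinate of $\chi$. Set all later entries equal to zero, and put $a_0=\infty$. We call
$$\mathbf a=(a_1,a_2,\dots),\qquad \mathbf b=(b_1,b_2,\dots)$$
the *corners* of $V$.

We have $a_0\ge b_1\ge a_1\ge b_2\ge\cdots$. Moreover $a_k=b_{k+1}$ for all $k\ge0$ except at most one index $i$, which we call the *gap* of $V$. The lower and upper parts of a cut at $(k,m)$ have gaps $k-1$ and $k$. Gap $0$ means that $V$ is finite-dimensional. For even $N$, gap $r$ means that $V=D^\pm$.

Exchanging $\lambda$ with another coordinate of $\chi$, and comparing $K$-types, gives the following realizations.

* **(R1)** The module $V$ is a quotient of some $I(\sigma,\lambda)$ with $\sigma^+=(a_1,\dots,a_s)$. Unless $V=D^\pm$, it is the lower part or the whole module, and we may take $\operatorname{Re}\lambda\ge0$.
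* **(R2)** If $V$ has gap $i\ge1$, it is a quotient of some $I(\sigma,\lambda)$ with $\sigma^+=(b_2,\dots,b_{s+1})$ and $\lambda=-l_i(a_i-1)$. Here $V$ is the upper part, or a summand of it.

The module $V$ is a quotient of at most one $I(\sigma,\lambda)$ with $\operatorname{Re}\lambda>0$. It is also both the upper part and a quotient of at most one $I(\sigma,\lambda)$. Indeed, in either case the corners determine $\sigma^+$, and then $\chi$ determines $\lambda$ and the sign of $\sigma_s$.

We also use the group $\widetilde G=SO(N,1)$, with maximal compact subgroup $\widetilde K$. Let $z\in\widetilde G\setminus G$ act by $-1$ on the hyperbolic plane defining the parabolic subgroup, and trivially on its orthogonal complement. Letting $z$ act by $\pm1$ in the inducing representation gives two extensions $I_\pm(\sigma,\lambda)$. The lower and upper parts extend as well. Thus $V$ lies in an irreducible $\widetilde G$-module $\widetilde V$, whose underlying $G$-module is $V$ or $D^+\oplus D^-$.

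## 3.Eequations for symmetry breaking operators

From now on $N\ge3$. Let $G'=SO_0(N-1,1)$ be the stabilizer of the basis vector $e_N$. Then $K'=SO(N-1)$ and $\mathfrak p'_{\mathbb C}=E'=e_N^\perp$. The principal series of $G'$ are denoted by $J(\tau,\nu)$, where $\tau$ has $r-1$ entries. Other objects attached to $G'$ carry a prime.

An *intertwiner* is a $(\mathfrak g',K')$-map $T:V\to W$. We write $[V:W]$ for the dimension of the space of intertwiners. For $V$ and $W$ as in Section 2, an intertwiner is given by one scalar for each pair $\kappa\prec\mu$ of a $K'$-type of $W$ and a $K$-type of $V$. By (2.2), the condition
$$T(xv)=x\,T(v),\qquad x\in E',\tag{3.1}$$
is a system of difference equations for these scalars.

### 3.1. Supports

**Lemma 1.** *Let $p:E\otimes V_{\mu'}\to V_\mu$ be a nonzero $K$-map, with $\mu'\ne0$. Then $p(E'\otimes V_{\mu'})=V_\mu$.*

**Proof.** Suppose $w\neq0$ is orthogonal to the image. Then $p^*w=e_N\otimes v$ with $v\ne0$. Let $I_{ab}$ be the standard generators of $so(N)$. The operator $\sum_{a<b}I_{ab}\otimes I_{ab}$ is a scalar on $p^*V_\mu$. It sends $e_N\otimes v$ to $\sum_{a<N}e_a\otimes I_{aN}v$, which lies in $E'\otimes V_{\mu'}$. Hence $I_{aN}v=0$ for all $a<N$. These elements generate $so(N)$, so $\mu'=0$, a contradiction. $\square$

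**Lemma 2.** *Let $V$ be irreducible, and let $T$ be a nonzero intertwiner from $V$ to any $(\mathfrak g',K')$-module. Put $S=\{\mu:\,T|_{V_\mu}\ne0\}$.*

1. *For $2\le k\le r$, some $\mu\in S$ has $|\mu_k|=b_k$.*
2. *For $1\le k\le s$, either some $\mu\in S$ has $\mu_k=a_k$, or else $k=1$, $a_1=0$, and $T$ is nonzero on the $K'$-fixed vector of $V_{\varepsilon_1}=E$.*

**Proof.** Take $\mu\in S$ with $|\mu_k|$ maximal, and suppose $|\mu_k|<b_k$. Let $\mu'$ be a $K$-type of $V$ obtained from $\mu$ by increasing $|\mu_k|$ by one. For $v\in V_{\mu'}$ and $x\in E'$, equation (3.1) gives $T(xv)=0$.

By maximality, $T$ kills every component of $xv$ except possibly the one in $V_\mu$. So it kills that one too. The corresponding coefficient in (2.2) is nonzero, since $\mu$ and $\mu'$ lie in the same irreducible constituent. By Lemma 1, $T$ vanishes on $V_\mu$. This contradiction proves the first claim.

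For the second claim, take $\mu\in S$ with $\mu_k$ minimal, suppose $\mu_k>a_k$, and put $\mu'=\mu-\varepsilon_k$. The same argument gives a contradiction unless $\mu'=0$. In that case $V_\mu=E$ and $T(E')=0$, so $T(e_N)\neq0$. $\square$

### 3.2. Continuation from integer points

Consider a family of pairs $(V_t,W_t)$ of modules for $\widetilde G$ and $\widetilde G'$, of the following kind.

* $V_t$ is either a fixed infinite-dimensional irreducible module, or $I_\pm(\sigma,\lambda)$ with $\sigma$ and the sign fixed.
* $W_t$ is either a fixed irreducible module, or $J_\pm(\tau,\nu)$ with $\tau$ and the sign fixed.

Here $t$ stands for whichever of $\lambda,\nu$ are free.

Let $V_{\le R}$ be the sum of the $K$-types with $\mu_1\le R$. Let $\mathcal S_R(t)$ be the space of $\widetilde K'$-maps $V_{\le R}\to W_t$ satisfying (3.1) for $v\in V_{\le R-1}$.

**Lemma 3.** *Suppose that, for every large $R$, the set of $t$ with $\mathcal S_R(t)\ne0$ is Zariski dense. Then for every $t$ there is a nonzero $(\mathfrak g',\widetilde K')$-map $V_t\to W_t$.*

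**Proof.** By (2.2), $\mathcal S_R(t)$ is the solution space of a finite linear system whose coefficients are polynomial in $t$. So it is nonzero for all $t$.

Fix $t$. For large $R$ the restriction $\mathcal S_{R+1}(t)\to\mathcal S_R(t)$ is injective. Indeed, suppose $T$ vanishes on $V_{\le R}$, and let $\mu_1=R+1$. For $v\in V_{\mu-\varepsilon_1}$ and $x\in E'$ we have $T(xv)=0$. The only component of $xv$ outside $V_{\le R}$ lies in $V_\mu$, and its coefficient $\lambda+l_1(R)$ is nonzero. Lemma 1 gives $T|_{V_\mu}=0$.

The dimensions of the $\mathcal S_R(t)$ are therefore positive and eventually non-increasing. So the restriction maps are eventually bijective, and the inverse limit is nonzero. $\square$

By Lemma 2, a nonzero intertwiner from an irreducible module is nonzero on $V_{\le a_1+1}$. So the hypothesis of Lemma 3 holds if, for generic $t$, the module $V_t$ is irreducible and a nonzero map $V_t\to W_t$ exists.

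**Proposition 1.** *Let $\tau\prec\sigma$. For all $\lambda,\nu$ and each choice of sign, there is a nonzero $(\mathfrak g',\widetilde K')$-map $I_+(\sigma,\lambda)\to J_\pm(\tau,\nu)$.*

**Proof.** Let $m\ge m'>R>\sigma_1^+$ be integers. The lower part of $I(\sigma,-l_1(m))$ is a finite-dimensional submodule $F$, whose highest weight $\Lambda$ satisfies $\Lambda^+=(m,\sigma^+)$. Similarly we get $F'\subset J(\tau,-l'_1(m'))$, with $\Lambda'^+=(m',\tau^+)$.

Regard $F$ and $F'$ as algebraic representations of the complex special orthogonal groups. Then $z$ acts on their extreme weight spaces by $(-1)^m$ and $(-1)^{m'}$. Since $\Lambda'\prec\Lambda$, there is a nonzero $SO(N,\mathbb C)$-map $F\to F'$.

Twist both modules by the $m$-th power of the sign character of $\widetilde G/G$. By Lemma 2 we obtain a nonzero element of $\mathcal S_R$ for the pair $(I_+,J_\delta)$, where $\delta=(-1)^{m-m'}$. For each $\delta$ these integer points are Zariski dense in $\mathbb C^2$. Now apply Lemma 3. $\square$

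### 3.3. Continuity of solutions

For a Harish-Chandra module $V$, let $V^\infty$ be its Casselman–Wallach globalization.

**Theorem 1.** *Let $\mathbf G$ be a connected reductive algebraic group over $\mathbb R$. Let $\mathbf H$ be a connected reductive $\mathbb R$-subgroup whose complexification has an open orbit on the flag variety of $\mathbf G_{\mathbb C}$. Let $\theta$ be a Cartan involution preserving $\mathbf H$. Let $V$ be a Harish-Chandra module for an open subgroup of $\mathbf G(\mathbb R)$, relative to the maximal compact subgroup defined by $\theta$. Then every $\mathfrak h$-invariant linear form on $V$ extends continuously to $V^\infty$.*

**Proof** is given in Appendix A.

The theorem applies to the diagonal subgroup $G'\subset G\times G'$ for the pairs
$$(GL_{n+1},GL_n),\qquad (O(p+1,q),O(p,q)),\qquad (SO(p+1,q),SO(p,q)),\qquad (U(p+1,q),U(p,q)).$$
It also applies to the complex general linear and orthogonal pairs, and to identity components.

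A $(\mathfrak g',K')$-map $V\to W$ is the same as an invariant form on $V\otimes W^\vee$. Continuous invariant forms correspond to continuous $G'$-maps $V^\infty\to W^\infty$ [KS2, Chapter 5]. Hence, for all these pairs,
$$\operatorname{Hom}_{\mathfrak g',K'}(V,W)=\operatorname{Hom}_{G'}(V^\infty,W^\infty).\tag{3.2}$$
For the full groups and irreducible $V,W$, the right side has dimension at most one [SZ]. So the same is true of the left side.

We return to Lorentz groups, and let $V,W$ be irreducible. The space of intertwiners $\widetilde V\to\widetilde W$ splits into an even and an odd part under $\widetilde K'/K'$. By (3.2) and [SZ] for $SO(N,1)\supset SO(N-1,1)$,
$$\text{each part has dimension at most }1,\qquad\text{so}\qquad[\widetilde V:\widetilde W]\le2.\tag{3.3}$$

At most one of $V,W$ is a discrete series. An element of $\widetilde K'\setminus K'$ exchanges $D^+$ and $D^-$. So if $V$ or $W$ is a discrete series, then
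$$[\widetilde V:\widetilde W]=2\,[V:W].\tag{3.4}$$

## 4. Branching law

### 4.1. Interlacing of corners

Let $V$ and $W$ be irreducible modules for $G$ and $G'$, with corners $\mathbf a,\mathbf b$ and $\mathbf a',\mathbf b'$. We say that they *interlace* if
$$a_1\ge a_1'\ge a_2\ge a_2'\ge\cdots,\qquad b_1\ge b_1'\ge b_2\ge b_2'\ge\cdots .\tag{4.1}$$
An interlacing pair is *separated* if
$$a'_k\le b_{k+1}\quad(k\ge0),\qquad\qquad a_k\le b'_k\quad(k\ge1).\tag{4.2}$$

**Theorem 2.** *Let $N\ge3$, and let $V,W$ be irreducible Harish-Chandra modules for $SO_0(N,1)$ and $SO_0(N-1,1)$. Then $\dim\operatorname{Hom}_{G'}(V^\infty,W^\infty)=[V:W]$, and this number equals*

* *$0$, if $V$ and $W$ do not interlace;*
* *$2$, if they interlace, are separated, and neither is a discrete series;*
* *$1$, in all other cases.*

Suppose an interlacing pair is not separated. Then exactly one of the following holds, for exactly one index $i$.

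* **(A)** $a_i\ge a_i'>b_{i+1}\ge b'_{i+1}$. Both $V$ and $W$ have gap $i$.
* **(B)** $a'_{i-1}\ge a_i>b'_i\ge b_{i+1}$. The gaps of $V$ and $W$ are $i$ and $i-1$.

If $V$ is finite-dimensional, then (4.1) says that $W$ is finite-dimensional and that the highest weights interlace. This is case (A) with $i=0$, and Theorem 2 is then the classical branching rule.

### 4.2. Upper bounds

The next lemma is the Bruhat argument used in [KS1], [KS2].

**Lemma 4.** *Suppose the irreducible module $W$ contains neither $\sigma$ nor $\check\sigma$ as a $K'$-type. Then*
$$[I(\sigma,\lambda):W]\le\sum_{n\ge0}\ \sum_{\tau\prec\sigma}\dim\operatorname{Hom}_{\mathfrak g',K'}\big(J(\tau,\lambda+\tfrac12+n),W\big).$$

**Proof.** By Theorem 1, an intertwiner gives a continuous invariant form $\beta$ on $I(\sigma,\lambda)^\infty\times(W^\vee)^\infty$. The orbits of $G'$ on $S^{N-1}$ are the equator and the two open hemispheres. Each hemisphere is isomorphic to $G'/K'$, and the fibres over the two poles are $\sigma$ and $\check\sigma$. By Frobenius reciprocity, $\beta$ vanishes on sections compactly supported off the equator.

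Let $F^n$ be the $G'$-stable space of sections vanishing to order $n$ on the equator. For a nonzero $w\in W^\vee$, the distribution $\beta(\cdot,w)$ has finite order, so it vanishes on some $F^n$. Since $W^\vee$ is irreducible, $\beta$ vanishes on $F^n$. Finally,
$$F^n/F^{n+1}\cong\bigoplus_{\tau\prec\sigma}J(\tau,\lambda+\tfrac12+n)^\infty .$$
The inequality follows by filtering the space of forms by $n$. $\square$

**Proposition 2.** *If $V,W$ are irreducible and $[V:W]\ne0$, then they interlace.*

**Proof.** A nonzero intertwiner is surjective, so every $K'$-type of $W$ satisfies $\kappa\prec\mu$ for some $K$-type $\mu$ of $V$. This gives
$$b'_k\le b_k\quad(k\le s),\qquad a'_k\ge a_{k+1}\quad(k\le r-1).$$
Lemma 2 gives
$$b'_k\ge b_{k+1}\quad(k\le r-1),\qquad a'_k\le a_k\quad(k\le s).$$
One inequality remains for each parity of $N$.

Let $N=2r$. We must show $b'_r\le b_r$. By (R1) or (R2), $V$ is a quotient of some $I(\sigma,\lambda)$ with $\sigma_{r-1}=b_r$. If $W$ contains $\sigma$, then $b'_r\le a'_{r-1}\le\sigma_{r-1}$. Otherwise, by Lemma 4, $W$ is a quotient of some $J(\tau,\nu)$ with $\tau\prec\sigma$. Then $b'_r\le|\tau_{r-1}|\le\sigma_{r-1}$.

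Let $N=2r+1$, and suppose $b'_r<b_{r+1}$. Take $I(\sigma,\lambda)$ from (R1), so that $\operatorname{Re}\lambda\ge0$ and $|\sigma_r|=a_r>b'_r$. By Lemma 4, $W$ is a quotient of some $J(\tau,\nu)$ with $\tau\prec\sigma$ and $\nu=\lambda+\frac12+n$.

In $J(\tau,\nu)$ the value $|\kappa_r|=|\sigma_r|$ occurs. So this module is cut at $(r,b'_r)$, and $\nu=b'_r+\frac12$. Then $\lambda$ is an integer with $0\le\lambda\le b'_r$. By definition $b_{r+1}\le\lambda$, a contradiction. $\square$

**Proposition 3.** *If $V,W$ interlace and are not separated, then $[V:W]\le1$.*

**Proof.** If one of them is a discrete series, use (3.3) and (3.4). The case $i=0$ is classical. Assume we are in neither situation.

In case (B), take $I(\sigma,\lambda)$ from (R1). Since $|\sigma_i|=a_i>b'_i$, Lemma 4 applies. All parameters $\lambda+\frac12+n$ have positive real part, so $W$ is a quotient of at most one module in the sum. That module contributes at most $1$, because its $K'$-types have multiplicity one.

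In case (A) we have $i\le r-1$. Take $I(\sigma,\lambda)$ from (R2). Since $|\sigma_i|=b_{i+1}<a'_i$, Lemma 4 applies again. Suppose $W$ is a quotient of $J(\tau,\nu)$ with $\tau\prec\sigma$. Then $|\tau_i|\le|\sigma_i|<a'_i$, so $W$ is the upper part. Again at most one module contributes, and it contributes at most $1$. $\square$

### 4.3. Existence

**Proposition 4.** *Let $V$ be irreducible and infinite-dimensional. Suppose that*
$$a_{k+1}\le\tau_k^+\le b_{k+1}\qquad(1\le k\le r-1).\tag{4.3}$$
*Then for every $\nu$,*
$$\sum_{W_1}[\widetilde V:W_1]\ge2,\tag{4.4}$$
*where $W_1$ runs over the irreducible constituents of $J(\tau,\nu)$.*

**Proof.** First let $\nu\notin\frac12\mathbb Z$. Then $J(\tau,\nu)$ is irreducible, with $\mathbf a'=\tau^+$ and $\mathbf b'=(\infty,\tau^+)$. Take $I(\sigma,\lambda)$ from (R1). By (4.3) we have $\tau\prec\sigma$, so Proposition 1 gives nonzero maps $I_+(\sigma,\lambda)\to J_\pm(\tau,\nu)$.

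Suppose $I(\sigma,\lambda)$ is cut at $(k,m)$. Then $k\ge2$, because $V$ is infinite-dimensional. By Proposition 2, the lower part can map to $J(\tau,\nu)$ only if $m\ge\tau^+_{k-1}$. The upper part can do so only if $m<\tau^+_{k-1}$. By (4.3), the condition that holds is the one for the part containing $V$.

Hence, with or without a cut, there are nonzero maps $\widetilde V\to J_\pm(\tau,\nu)$ for both signs. By Lemma 3 they exist for all $\nu$. Thus $[\widetilde V:J(\tau,\nu)]\ge2$, which implies (4.4). $\square$

**Proof of Theorem 2.** By (3.2) and Proposition 2, we may assume that $V,W$ interlace. We may also assume that $V$ is infinite-dimensional.

Realize $W$ in $J(\tau,\nu)$ by (R2) in case (A), and by (R1) otherwise. In case (A) we have $\tau_k^+=b'_{k+1}$, and (4.3) holds because (B) fails. Otherwise $\tau_k^+=a'_k$, and (4.3) holds because (A) fails. So (4.4) is available.

*The separated case.* Suppose $J(\tau,\nu)$ is cut at $(k,m)$. If $W$ is the lower part, then $m=b'_k\ge a_k$, so the upper part does not interlace with $V$. If $W=D^\pm$, then $m+1=a'_r\le b_{r+1}$, so the lower part does not interlace with $V$.

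Thus, with or without a cut, (4.4) gives $[\widetilde V:\widetilde W]\ge2$. Now (3.3) and (3.4) give the stated value.

*The non-separated case, $1\le i\le r-1$.* Here $\widetilde V=V$, and $J(\tau,\nu)$ is cut at $(i,m)$ with $b_{i+1}\le m<a_i$. Both parts are irreducible. The lower part has $b'_i=m<a_i$, and the upper part has $a'_i=m+1>b_{i+1}$. So neither is separated from $V$.

By Propositions 2 and 3, each part contributes at most $1$ to (4.4). Hence each contributes exactly $1$.

*The non-separated case, $i=r$, $N$ even.* Only (B) is possible. Then $V=D^\pm$, and $J(\tau,\nu)=W$ is irreducible. Formulas (4.4), (3.3) and (3.4) give $[V:W]=1$.

*The non-separated case, $i=r$, $N$ odd.* Here $J(\tau,\nu)$ is cut at $(r,m)$ with $b_{r+1}\le m<a_r$. As before, the lower part contributes at most $1$ to (4.4). So $D^+\oplus D^-$ contributes, and (3.3), (3.4) settle case (A).

In case (B) we continue in $\lambda$ instead. Take $\sigma$ from (R2) for $V$, so that $\sigma^+=(a_1,\dots,a_{r-1},b_{r+1})$. Then $a'_k\le\sigma_k^+\le b'_k$ for all $k$. Hence for $\lambda\notin\frac12\mathbb Z$ the modules $I(\sigma,\lambda)$ and $W$ interlace and are separated.

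By the separated case and (3.3), there are intertwiners of both signs. Lemma 3 then gives $[I(\sigma,\lambda):W]\ge2$ for every $\lambda$. At $\lambda=-l_r(a_r-1)$ the upper part is $V$. The lower part has $b_r=a_r-1<a'_{r-1}$, so it is not separated from $W$ and contributes at most $1$. Therefore $[V:W]\ge1$, and Proposition 3 completes the proof. $\square$

**Remark.** Theorem 2 also gives the law for $SO(N,1)\supset SO(N-1,1)$. If $[\widetilde V:\widetilde W]=2$, then both relative signs occur, each once. If $[\widetilde V:\widetilde W]=1$, then exactly one occurs. For $i\ge1$ it can be read from the proof of Proposition 3, since $z$ acts by $-1$ on the conormal line of the equator. If $\widetilde V$ and $\widetilde W$ are quotients of the modules $I_\delta$ and $J_{\delta'}$ used there, the condition is $\delta\delta'=(-1)^n$. Here $n=a_i-a'_i$ in case (A), and $n=b'_i-b_{i+1}$ in case (B).

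## 5. Examples

**Trivial infinitesimal character.** For $1\le i\le s$, the module with gap $i$ has $\mathbf a=(1^i)$ and $\mathbf b=(\infty,1^{i-1})$. It interlaces exactly with those $G'$-modules of trivial infinitesimal character whose gap is $i$ or $i-1$. The multiplicity is one, in agreement with [KS2].

**The case $N=3$.** Let $V=I(\sigma,\lambda)$ be irreducible, and let $W$ be trivial. Condition (4.1) reads $b_2=0$, that is, $\sigma=0$ or $\lambda=0$. The multiplicity is $2$ if $\sigma=0$, and $1$ if $\sigma\neq0$ and $\lambda=0$.

**The case $N=7$.** Take
$$\mathbf a=(5,3,0),\quad \mathbf b=(\infty,4,3,0),\qquad \mathbf a'=(4,2,0),\quad \mathbf b'=(\infty,4,1).$$
The gaps are $1$ and $2$. The pair interlaces and is separated, so the multiplicity is $2$. The finite-dimensional modules with the same infinitesimal characters have highest weights $(4,4,3,0)$ and $(3,1,1)$, and there is no intertwiner between them.

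## Appendix A. Automatic continuity

Here we prove Theorem 1. Restriction to the identity component does not change $V^\infty$. So in this appendix $G$ and $H$ denote the identity components of $\mathbf G(\mathbb R)$ and $\mathbf H(\mathbb R)$, and $K=G^\theta$.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Identify $\mathfrak g$ with its dual by an invariant form $B$ that is $\theta$-invariant, negative on $\mathfrak k$ and positive on $\mathfrak p$. For $X\in\mathfrak g_{\mathbb C}$ put $X^*=-\theta\overline X$, so that $B(X,X^*)>0$ when $X\ne0$.

Let $Z=\mathbf G_{\mathbb C}/\mathbf H_{\mathbb C}$ and $Y=G/H$, with base points $o$. The natural map $j:Y\to Z$ is a finite covering of a component of $Z(\mathbb R)$. Put
$$\mathcal M=\mathcal D_Z\otimes_{U(\mathfrak g)}V .$$
A solution of $\mathcal M$ in a space of functions is a $\mathfrak g$-map from $V$ to that space. In particular, formal solutions at $o$ are the same as $\mathfrak h$-invariant linear forms on $V$.

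We use the following published results.

* **(D1)** The module $\mathcal M$ is regular holonomic [Li].
* **(D2)** Formal solutions of a regular holonomic module converge [KK].
* **(D3)** Consider an algebraic regular holonomic module on a smooth real variety. An analytic solution on a component of the real points is tempered, that is, it extends to a distribution on a smooth compactification [Ka, §8]; see also [Li].
* **(D4)** The micro-support $SS$ of the solution complex is the characteristic variety. Under a non-characteristic map, the micro-support of the inverse image lies in the image of the micro-support. If $\phi$ is proper and $d\phi\notin SS(F)$ on $\{c\le\phi<c'\}$, then $R\Gamma(\{\phi<c'\},F)\to R\Gamma(\{\phi<c\},F)$ is an isomorphism [KSch, 11.3.3, 5.4.13, 5.4.19].
* **(D5)** The algebra $\mathbb C[\mathfrak h_{\mathbb C}^\perp]^{\mathbf H}=\mathbb C[T^*Z]^{\mathbf G}$ is finite over the image of $\mathbb C[\mathfrak g_{\mathbb C}]^{\mathbf G}$ [Kn].

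By (D5), all invariants of positive degree vanish on nilpotent elements of $\mathfrak h_{\mathbb C}^\perp$. By the Hilbert–Mumford criterion, each such element is contracted to zero by a one-parameter subgroup of $\mathbf H_{\mathbb C}$.

For $y=gH$ put $\mathfrak h_y=\operatorname{Ad}(g)\mathfrak h$. The associated variety of $V$ consists of nilpotent elements of $\mathfrak p_{\mathbb C}$. So the fibre over $j(y)$ of the characteristic variety of $\mathcal M$ is contained in
$$C_y=\{\xi\in\mathfrak p_{\mathbb C}\cap\mathfrak h_{y,\mathbb C}^\perp:\ \xi\text{ is nilpotent}\}.$$
The transposed differential of $j$ is $\xi\mapsto\operatorname{Re}\xi$. Elements of $i\mathfrak p$ are semisimple, so $j$ is non-characteristic. Thus $F=j^{-1}R\mathcal Hom_{\mathcal D}(\mathcal M,\mathcal O_Z)$ satisfies
$$SS(F)\cap T^*_yY\subset\operatorname{Re}C_y .\tag{A.1}$$
This complex lies in non-negative degrees. Its cohomology sheaf in degree zero is the sheaf $\mathcal F$ of $\mathfrak g$-maps from $V$ to real analytic functions on $Y$.

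Since $\mathbf G/\mathbf H$ is affine, there is a real algebraic representation $L$ of $\mathbf G$ and a vector $u\in L$ with closed orbit and stabilizer $\mathbf H$. Choose an inner product on $L$ for which $X^*$ is the adjoint of $X$. Extend it to a Hermitian form on $L_{\mathbb C}$, linear in the first argument. For $w\in L$ define $\Phi(w)\in\mathfrak p$ by
$$B(\Phi(w),X)=\langle Xw,w\rangle,\qquad X\in\mathfrak g_{\mathbb C}.\tag{A.2}$$

The next lemma is standard Kempf–Ness theory [KN].

**Lemma 5.** *The vector $u$ can be chosen so that $\phi(gH)=\|gu\|^2$ is proper on $Y$, attains its minimum exactly on $Ko$, and has no other critical points.*

**Proof.** Replace $u$ by a point of least norm in the closed set $Gu\cap L^{\mathfrak h}$. Its stabilizer is a conjugate of $\mathbf H$ whose Lie algebra contains $\mathfrak h$, so it is still $\mathbf H$.

Since $\mathfrak h^*=\mathfrak h$ and $\mathfrak hu=0$, formula (A.2) shows that $\Phi(u)$ commutes with $\mathfrak h$. The curve $\exp(t\Phi(u))u$ therefore stays in $Gu\cap L^{\mathfrak h}$. Minimality gives $\Phi(u)=0$.

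By Mostow's decomposition [Mo], $Y=K\exp(\mathfrak p\cap\mathfrak h^\perp)\,o$. For nonzero $X\in\mathfrak p\cap\mathfrak h^\perp$, the function $t\mapsto\|e^{tX}u\|^2$ is strictly convex and has derivative zero at $t=0$. It tends to infinity uniformly for $X$ on the unit sphere. All assertions follow. $\square$

For $y=gH$ write $u_y=gu$. Then $d\phi(y)=2\Phi(u_y)$.

**Lemma 6.** *If $\Phi(u_y)\in\operatorname{Re}C_y$, then $\Phi(u_y)=0$.*

**Proof.** Let $\Phi(u_y)=\operatorname{Re}\xi$ with $\xi\in C_y$. By the consequence of (D5) noted above, there is a one-parameter subgroup $\gamma$ that fixes $u_y$ and for which $\xi$ has only positive weights.

Let $Q$ be the parabolic subgroup defined by $\gamma$. We have $\mathbf G_{\mathbb C}=UQ$, where $U$ is the compact form with Lie algebra $\mathfrak k+i\mathfrak p$. Some conjugate of $\gamma$ has a self-adjoint generator, so some $Q$-conjugate of $\gamma$ has one too. Call this generator $A$, so that $A^*=A$.

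The group $Q$ preserves the filtrations by weights of $\gamma$. Hence $\xi$ has only positive $A$-weights, and
$$u_y=\sum_{n\ge0}u_n,\qquad Au_n=nu_n,$$
is an orthogonal sum.

Since $\xi\in\mathfrak p_{\mathbb C}$, we have $\operatorname{Re}\xi=\frac12(\xi+\xi^*)$. The element $\xi^*$ has only negative $A$-weights. So $B(\operatorname{Re}\xi,A)=0$, and (A.2) with $X=A$ gives
$$\sum_{n\ge0}n\,\|u_n\|^2=0 .$$
Thus $u_y=u_0$.

Now take $X=\xi^*$ in (A.2). The vector $\xi^*u_0$ has only negative weights, so it is orthogonal to $u_0$. Also $B(\xi^*,\xi^*)=0$. We get $B(\xi,\xi^*)=0$, and so $\xi=0$. $\square$

**Proof of Theorem 1.** Let $\eta$ be an $\mathfrak h$-invariant form on $V$. By (D1) and (D2), it defines a germ $f_o\in\mathcal F_o$ with $f_o(v)(o)=\eta(v)$.

The group $K$ acts on $\mathcal F$ by $(kf)(v)(y)=f(k^{-1}v)(k^{-1}y)$. The germ $f_o$ is fixed by the connected group $K\cap H$. Each local section is a $\mathfrak k$-map, so it agrees with its translates by elements of $K$ near the identity. Hence $ko\mapsto kf_o$ is a section of $\mathcal F$ over the compact set $Ko$. By Lemma 5 it extends to $\{\phi<c\}$ for some $c>\min\phi$.

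By (A.1) and Lemmas 5 and 6, $d\phi(y)\notin SS(F)$ for all $y\notin Ko$. By (D4), the section extends uniquely to every set $\{\phi<c'\}$ with $c'>c$, and hence to $Y$.

We obtain a $(\mathfrak g,K)$-map $v\mapsto f_v$ from $V$ to analytic functions on $G$, with the action by left translation, such that $f_v(1)=\eta(v)$. It is a solution of the pull-back of $\mathcal M$ to $\mathbf G$, which is again regular holonomic. By (D3), each $f_v$ is a tempered distribution.

Each $f_v$ is left $K$-finite and finite under the centre of $U(\mathfrak g)$. By [HC, Theorem 1], $f_v=\alpha*f_v$ for some $\alpha\in C_c^\infty(G)$. Therefore $f_v$ and all its left derivatives are $O(\|g\|^d)$, with a single exponent $d$. Since $V$ is finitely generated, $d$ can be chosen independently of $v$.

The smooth functions satisfying these bounds form a smooth Fréchet representation of moderate growth. By the Casselman–Wallach theorem [BK], the map $v\mapsto f_v$ extends continuously to $V^\infty$. Evaluation at $1$ gives the required extension of $\eta$. $\square$

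## References

[AGKL] A. Aizenbud, D. Gourevitch, B. Krötz, G. Liu, *Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture*, Math. Z. 283 (2016).

[BD] E. van den Ban, P. Delorme, *Quelques propriétés des représentations sphériques pour les espaces symétriques réductifs*, J. Funct. Anal. 80 (1988).

[BK] J. Bernstein, B. Krötz, *Smooth Fréchet globalizations of Harish-Chandra modules*, Israel J. Math. 199 (2014).

[BOO] T. Branson, G. Ólafsson, B. Ørsted, *Spectrum generating operators and intertwining operators for representations induced from a maximal parabolic subgroup*, J. Funct. Anal. 135 (1996).

[FO] J. Frahm, B. Ørsted, *The compact picture of symmetry-breaking operators for rank-one orthogonal and unitary groups*, Pacific J. Math. 302 (2019).

[GKhL] A. Galiullin, S. Khoroshkin, M. Lyachko, *Zhelobenko–Stern formulas and $B_n$ Toda wave functions*, arXiv preprint (2024).

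[GKL] A. Gerasimov, S. Kharchev, D. Lebedev, *Representation theory and quantum inverse scattering method: the open Toda chain and the hyperbolic Sutherland model*, Int. Math. Res. Not. (2004).

[HC] Harish-Chandra, *Discrete series for semisimple Lie groups II*, Acta Math. 116 (1966).

[Hi] T. Hirai, *On infinitesimal operators of irreducible representations of the Lorentz group of $n$-th order*, and *On irreducible representations of the Lorentz group of $n$-th order*, Proc. Japan Acad. 38 (1962).

[J] F. Januszewski, *The archimedean Ichino–Ikeda constant for $U(n-1,1)\supset U(n-2,1)$ and period relations of Grobner, Harris and Lin*, arXiv:2611.39944.

[Ka] M. Kashiwara, *The Riemann–Hilbert problem for holonomic systems*, Publ. RIMS 20 (1984).

[KK] M. Kashiwara, T. Kawai, *On holonomic systems of microdifferential equations III*, Publ. RIMS 17 (1981).

[KN] G. Kempf, L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. 732 (1979).

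[Kn] F. Knop, *Weylgruppe und Momentabbildung*, Invent. Math. 99 (1990).

[KS1] T. Kobayashi, B. Speh, *Symmetry breaking for representations of rank one orthogonal groups*, Mem. Amer. Math. Soc. 238 (2015).

[KS2] T. Kobayashi, B. Speh, *Symmetry breaking for representations of rank one orthogonal groups II*, Lecture Notes in Math. 2234 (2018).

[KS3] T. Kobayashi, B. Speh, *How does the restriction of representations change under translations? A story for the general linear groups and the unitary groups*, arXiv preprint (2025).

[KSch] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[Li] W.-W. Li, *On the regularity of $D$-modules generated by relative characters*, Transform. Groups 27 (2022).

[Lo] H. Y. Loke, *Trilinear forms of $\mathfrak{gl}_2$*, Pacific J. Math. 197 (2001).

[Mo] G. D. Mostow, *Some new decomposition theorems for semi-simple groups*, Mem. Amer. Math. Soc. 14 (1955).

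[PV] V. Pérez-Valdés, *On sporadic symmetry breaking operators for principal series representations of the de Sitter and Lorentz groups*, arXiv preprint (2025).

[SZ] B. Sun, C.-B. Zhu, *Multiplicity one theorems: the Archimedean case*, Ann. of Math. 175 (2012).

[ZS] D. P. Zhelobenko, A. I. Stern, *Representations of Lie Groups*, Nauka, 1983.
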